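\documentclass[12pt,reqno]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage[margin=3cm, a4paper]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\supp}{\operatorname{supp}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\begin{document}

\title[Sharp uniqueness for the planar Euler equations]{The sharp threshold for unconditional uniqueness of the planar Euler equations in the Triebel-Lizorkin spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the unforced Euler equations in the class $C([0,T];F^s_{p,q}(\R^2))$ are determined by their initial data if and only if $s\geq 1+2/p$. In particular, uniqueness fails in $C([0,T];H^s)$ for every $s<2$. The recent unforced counterexamples \cite{Choi,Co,HQSZ1,HQSZ2} control only Lebesgue norms of the vorticity. Our proof combines a cascade of instabilities with polynomial bounds, over long times, for all derivatives of concentrated vortices.
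\end{abstract}

\maketitle

\section{Introduction}

We study the incompressible Euler equations in the plane, without external force:
\begin{align}\label{euler}
\partial_t u+u\cdot\nabla u+\nabla \Pi=0,\quad \nabla\cdot u=0,\quad u(0,x)=u_0(x).
\end{align}
Here $u$ is the velocity and $\Pi$ is the pressure. The vorticity $\omega=\partial_1u_2-\partial_2u_1$ is transported by $u$.

The Cauchy theory in $\R^d$ is governed by the exponent $s=1+d/p$. Above it, local solutions were constructed in Sobolev spaces in \cite{Ka72,KP88} and in Triebel-Lizorkin spaces in \cite{Ch02,CMZ}. For critical spaces see \cite{Vi99,Ch03,GLY}. Guo and Li \cite{GL} proved well-posedness in the sense of Hadamard in $F^s_{p,q}$ for $s>1+d/p$, $1<p,q<\infty$, and for $s\geq d+1$, $p=1\leq q<\infty$. At and below the critical exponent, solutions can leave the space of their data instantly \cite{BL,CMO}. These negative results do not say whether a solution that \emph{stays} in the space is determined by its datum.

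For $s\geq 1+d/p$ it is, by the method of Yudovich \cite{Yu63,Yu95}; see also \cite{Vi99}. With an external force, Vishik \cite{Vi18} proved non-uniqueness for $L^p$ vorticity, and Castro, Faraco, Mengual and Solera \cite{CFMS} extended this to the supercritical Sobolev range. Without force, Bru\`e, Colombo and Kumar \cite{BCK} reached $L^p$ vorticity for some $p>1$. Very recently Choi \cite{Choi}, Coiculescu \cite{Co}, and Hou, Qin, Song and Zhang \cite{HQSZ1,HQSZ2} reached every finite $p$. These theorems place the velocity in $W^{1,p}$, so they leave the range $1<s<1+2/p$, a full derivative when $p=2$. The vorticities in \cite{Choi,HQSZ1,HQSZ2} are sums of patches and do not belong to $H^{1/2}$.

The aim of this paper is to close this gap. By a solution on $[0,T]$ we mean a divergence free field $u\in L^\infty(0,T;L^r)$, for some $2<r<\infty$, which is continuous in time with values in $\mathcal S'$ and satisfies $\partial_tu+\mathbb P\nabla\cdot(u\otimes u)=0$, where $\mathbb P$ is the Leray projector. We say that \emph{unconditional uniqueness} holds in a space $\mathcal X$ if, for every $T>0$, two solutions in $C([0,T];\mathcal X)$ with the same datum coincide. Our main result is the following.

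\begin{thm}\label{main}
Let $s\in\R$, $1\leq p<\infty$, $1\leq q\leq\infty$, and let $\mathcal X$ be $F^s_{p,q}(\R^2)$ or $B^s_{p,q}(\R^2)$. Unconditional uniqueness holds in $\mathcal X$ if and only if $s\geq 1+2/p$.
\end{thm}

The new part is the failure of uniqueness. One datum serves for all the spaces.

\begin{thm}\label{example}
There are a divergence free field $u_0$, with compactly supported vorticity and invariant under the rotation by $\pi/4$, and pairwise distinct solutions $u^h$, $h\in[1,2]$, of \eqref{euler} on $[0,1]$ with datum $u_0$, having the following properties.
\begin{itemize}
\item[(1)] (Regularity): $u^h\in C([0,1];B^s_{p,q})$ for all $1\leq p,q\leq\infty$ and $s<1+2/p$. The same holds for $F^s_{p,q}$ when $p<\infty$. Moreover $u^h(t)$ is smooth away from the origin, and for all $n\geq0$ and $0<\alpha<1$,
\begin{align}\label{pointwise}
|\nabla^nu^h(t,x)|\leq C_{n,\alpha}|x|^{1-n-\alpha},\qquad 0\leq t\leq1,\quad 0<|x|\leq5 .
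\end{align}
\item[(2)] (Immediate branching): there are times $T_k\downarrow0$ at which $u^h$ is not invariant under the rotation by $\pi/4$. Thus $u^h$ and its rotation are solutions with datum $u_0$ which differ on every interval $[0,T]$.
\item[(3)] (Approximation): $u^h$ is the limit, in all the spaces in (1), of a sequence of smooth solutions with compactly supported vorticity.
\end{itemize}
\end{thm}

\begin{rem}
The solutions belong to $C([0,1];H^s)$ for all $s<2$, and their vorticities belong to $C([0,1];W^{1,p})$ for all $p<2$. By (3) they conserve the energy and all $L^p$ norms of the vorticity, $p<\infty$. The scaling $u\mapsto \epsilon u(\epsilon t,x)$ gives examples on any bounded time interval, as small as we like in any one of the norms in (1).
\end{rem}

\begin{rem}
Continuous dependence, proved in \cite{GL} above the critical exponent, fails below it even when a priori bounds are assumed. Indeed, interlace the sequences in (3) for two values of $h$. This gives smooth solutions, bounded in $C([0,1];F^s_{p,q})$, whose data converge in $F^s_{p,q}$ but which do not converge as distributions. We make no claim about $\R^d$ with $d\geq3$, or about solutions which start in a critical space and leave it.
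\end{rem}

Our datum consists of nested regular octagons of small smooth vortices. Each octagon is unstable, and when it breaks up, its far field triggers the next larger one. The idea of such a cascade is that of \cite{Choi,Co,HQSZ1,HQSZ2}. Symmetry breaking in a nested configuration appears in \cite{Co}, the selection of phases by nested intervals in \cite{HQSZ1}, and the Laplace transform of a complete unstable orbit in \cite{HQSZ2}.

The main difficulty is to keep derivatives under control. The small octagons break up almost at once, and afterwards their vortices turn over an unbounded number of times. Even an exponential bound for the vorticity gradient would be far too weak. Proposition~\ref{longtime} gives polynomial bounds for all derivatives along the whole motion, whether or not that motion is stable. It rests on a normal form of high order and on Arnold's quadratic form \cite{Ar}. High order expansions of concentrated vortices, combined with weighted energy estimates, were used in \cite{Ga,DDMW,DG}. For confinement without control of derivatives see \cite{MP,Me}, and for a normal form for patch boundaries see \cite{Choi}.

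We now fix some notation. We identify $\R^2$ with $\C$ and write $x^\perp=ix$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\{f,g\}=\nabla^\perp f\cdot\nabla g$. Set
\[
G(x)=\frac1{2\pi}\log|x|,\qquad K(x)=\nabla^\perp G(x)=\frac{i}{2\pi\bar x},
\]
so that $u=K*\omega$. The ball with centre $x$ and radius $r$ is $B(x,r)$, and $B(r)=B(0,r)$. The angular derivative is $\partial_\theta$. A field $u$ is invariant under a rotation $\mathcal R$ if $u(\mathcal Rx)=\mathcal Ru(x)$. The letters $c,C$ denote positive constants which may vary.

Let $S_0$ and $\Delta_j$, $j\geq0$, be the inhomogeneous Littlewood-Paley operators. With the usual changes for $q=\infty$,
\begin{align*}
\|f\|_{F^s_{p,q}}&=\Big\|\Big(|S_0f|^q+\sum_{j\geq0}2^{jsq}|\Delta_jf|^q\Big)^{1/q}\Big\|_{L^p},\\
\|f\|_{B^s_{p,q}}&=\Big(\|S_0f\|_{L^p}^q+\sum_{j\geq0}2^{jsq}\|\Delta_jf\|_{L^p}^q\Big)^{1/q}.
\end{align*}
Both spaces lie between $B^s_{p,1}$ and $B^s_{p,\infty}$, and
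\begin{align}\label{interp}
\|f\|_{B^s_{p,1}}\leq C\|f\|_{L^p}^{1-s/n}\|f\|_{W^{n,p}}^{s/n},\qquad 0<s<n;
\end{align}
see \cite{Tr}. We also use that a vorticity in $C_c^\infty(\R^2)$ generates a unique global smooth solution, whose flow depends continuously on the datum \cite{MB}.

Section~\ref{aux} contains the estimates for a single octagon. In Section~\ref{proof} we build the cascade and prove both theorems. The appendix gives the known uniqueness argument for $s\geq1+d/p$.

\section{Auxiliary results}\label{aux}

Fix $\Theta\in C^\infty(\R)$ with $\Theta'<0$ on $[0,1/2)$ and $\Theta=0$ on $[1/2,\infty)$. Put
\[
I=|y|^2/2,\qquad \Omega_*=\Theta(I),\qquad W=-\Theta'(I),
\]
and normalize $\Theta$ by $\int\Omega_*=2\pi$. Then $\nabla G*\Omega_*=\sigma y$, where $\sigma$ is smooth, radial and positive. Let $\langle f,g\rangle_W=\int fgW\,dy$, and define
\[
\LL g=\sigma g+G*(Wg).
\]
This operator is bounded and symmetric on $L^2(W)$, and it commutes with rotations. Since $\nabla\Omega_*=-Wy$, we have $\LL y_1=\LL y_2=0$. Let $\mathcal H\subset L^2(W)$ consist of the functions with zero angular mean which are orthogonal to $y_1$ and $y_2$.

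\begin{lem}\label{coercive}
We have $\langle \LL g,g\rangle_W\geq c\|g\|_W^2$ on $\mathcal H$. If $R\in C^\infty(\overline{B(4)})$ has zero angular mean and is orthogonal to $y_1,y_2$, there is a unique $g$ with the same properties such that $\LL g=R$ on $B(4)$. The map $R\mapsto g$ is continuous in $C^\infty$.
\end{lem}

\begin{proof}
Let $k(r,\rho)=\min(r,\rho)/\max(r,\rho)$. On the mode $g(r)e^{im\theta}$, $m\geq1$, the quadratic form is a fixed positive multiple of
\[
Q_m(g)=\int_0^1\sigma W|g|^2r\,dr-\frac1{2m}\int_0^1\!\!\int_0^1k^m\,W(r)W(\rho)g(r)\overline{g(\rho)}\,r\rho\,dr\,d\rho .
\]
The identity $\LL y_1=0$ says that $\sigma(r)r=\frac12\int_0^1kW(\rho)\rho^2d\rho$. Writing $g=rf$ and $d\mu=Wr^3dr$, and using $k\geq r\rho$, we get
\begin{align*}
Q_1(g)&=\frac14\iint k\,W(r)W(\rho)r^2\rho^2|f(r)-f(\rho)|^2dr\,d\rho\\
&\geq\frac14\iint|f(r)-f(\rho)|^2d\mu(r)d\mu(\rho).
\end{align*}
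Thus $Q_1\geq0$. If $\int f\,d\mu=0$, which is the orthogonality to $y_1,y_2$, the last expression equals $c\int W|g|^2r\,dr$. For $m\geq2$, the inequalities $k^m\leq k$ and $Q_1(|g|)\geq0$ give $Q_m(g)\geq(1-\frac1m)\int\sigma W|g|^2r\,dr$. This proves the first claim.

Hence $\LL$ is invertible on $\mathcal H$. Solve $\LL g=R$ there and extend $g$ to $B(4)$ by $g=\sigma^{-1}(R-G*(Wg))$. Elliptic regularity gives the remaining claims.
\end{proof}

We next consider eight vortices, labelled by $j\in\mathbb Z/8\mathbb Z$. The point vortex system is
\begin{align}\label{pv}
\dot z_j=V^0_j(z):=\sum_{l\neq j}\frac{i}{\bar z_j-\bar z_l}.
\end{align}
It conserves $\sum|z_j|^2$ and $\sum_{j<l}\log|z_j-z_l|$. Let $z^*_j=e^{i\pi j/4}$ be the regular octagon. There is $c_0>0$ with the following property. If $z_{j+2}=iz_j$, and both conserved quantities are within $1$ of their values at $z^*$, then
\begin{align}\label{apart}
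2c_0\leq|z_j|\leq 3/2,\qquad |z_j-z_l|\geq 2c_0\quad(j\neq l).
\end{align}
Indeed, the first quantity bounds $|z_j|$ from above, the second then bounds the distances from below, and $|z_j-z_{j+2}|=\sqrt2|z_j|$. Define
\[
\ZZ=\{z\in\C^8: c_0\leq|z_j|\leq2,\ |z_j-z_l|\geq c_0\ (j\ne l)\},\qquad \mathcal A=\{c_0/2<|x|<3\}.
\]

Let $\omega=\sum\omega_j$, where each $\omega_j$ has mass $2\pi$ and solves
\begin{align}\label{cluster}
\partial_t\omega_j+(K*\omega+2\pi\gamma K+v)\cdot\nabla\omega_j=0 .
\end{align}
Here $\gamma\in[0,1]$ is a constant, and $v(t,x)$ is continuous, divergence free and curl free on $\mathcal A$. For a small $\e>0$, define the centres and the profiles by
\[
z_j=\frac1{2\pi}\int x\,\omega_j\,dx,\qquad \Omega_j(y)=\e^2\omega_j(z_j+\e y).
\]
Suppose that $z\in\ZZ$ and $\supp\Omega_j\subset B(2)$. For $|y|\leq5$ set
\begin{align*}
P_j[z,\Omega](y)&=\sum_{l\neq j}\int G\big(z_j-z_l+\e(y-y')\big)\Omega_l(y')\,dy'+2\pi\gamma G(z_j+\e y),\\
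U_j[z,\Omega]&=\frac1{2\pi\e}\int\Omega_j\nabla^\perp P_j[z,\Omega]\,dy .
\end{align*}
Both expressions are smooth up to $\e=0$. Let $\psi$ be a stream function of $v$ near $z_j$. Then \eqref{cluster} gives
\begin{gather}
\dot z_j=U_j[z,\Omega]+\frac1{2\pi}\int v(z_j+\e y)\Omega_j\,dy,\qquad \e^2\partial_t\Omega_j+\{\Psi_j,\Omega_j\}=0,\label{core}\\
\Psi_j=G*\Omega_j+P_j[z,\Omega]+\psi(z_j+\e y)+\e\,\dot z_j^\perp\cdot y.\nonumber
\end{gather}

Let $\Phi_j=\Phi_j(z;\cdot)$ be area preserving diffeomorphisms of $\R^2$ depending on $z$. For $\dot z\in\C^8$, the field $(\nabla\Phi_j)^{-1}(\dot z\cdot\nabla_z)\Phi_j$ is divergence free. Let $S_j[\dot z]$ be its stream function vanishing at $0$. By the chain rule, $\Omega_j\circ\Phi_j(z(t))$ is transported by the field
\begin{align}\label{frame}
\e^{-2}\nabla^\perp\big(\Psi_j\circ\Phi_j-\e^2S_j[\dot z]\big).
\end{align}
With the $\Phi_j$ we associate
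\begin{gather*}
\Omega^a_j=\Omega_*\circ\Phi_j^{-1},\qquad \omega^a(z;x)=\sum_j\e^{-2}\Omega^a_j\Big(\frac{x-z_j}{\e}\Big),\qquad V_j(z)=U_j[z,\Omega^a],\\
\Psi^a_j=G*\Omega^a_j+P_j[z,\Omega^a]+\e V_j^\perp\cdot y,\qquad H_j=\Psi_j^a\circ\Phi_j-\e^2S_j[V].
\end{gather*}
If $H_j$ were radial, $\omega^a$ would solve \eqref{cluster} with $v=0$ along $\dot z=V(z)$. We can achieve this to any order.

\begin{prop}\label{normal}
For every $M\geq1$ there are $\e_0>0$ and area preserving diffeomorphisms $\Phi_j$, smooth in $(z,\gamma,\e,y)\in\ZZ\times[0,1]\times[0,\e_0]\times\R^2$ and equal to the identity at $\e=0$, such that:
\begin{itemize}
\item[(1)] $\int y\,\Omega^a_j\,dy=0$;
\item[(2)] $\|H_j-H_j^0\|_{C^2(B(3))}\leq C\e^M$, where $H^0_j$ is the angular mean of $H_j$;
\item[(3)] if $z$ is rotated about the origin or relabelled, then $V$ and the eight terms of $\omega^a$ are rotated or relabelled in the same way.
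\end{itemize}
In particular $V=V^0+O(\e+\gamma)$ in $C^1(\ZZ)$.
\end{prop}

\begin{proof}
We take $\Phi_j=\exp(\nabla^\perp h_j)-c_j$. Here $\exp$ is the time one map, $h_j$ is a polynomial in $\e$ without constant term whose coefficients are supported in $B(4)$, and the constant $c_j$ is determined by (1). At $\e=0$, the function $H_j$ equals $G*\Omega_*$ plus a constant. Starting from $h_j=0$ and $n=1$, assume inductively that
\[
H_j-H_j^0=\e^nR_j+O(\e^{n+1})\quad\text{on }B(3),\ \text{for all }j .
\]
The Taylor coefficient $R_j$ is smooth on $\overline{B(4)}$ and has zero angular mean.

We first check that $R_j$ is orthogonal to $y_1,y_2$. The calculation behind \eqref{frame} gives
\[
\e^2V\cdot\nabla_z\Omega^a_j+\{\Psi^a_j,\Omega^a_j\}=\{H_j,\Omega_*\}\circ\Phi_j^{-1}=(W\partial_\theta H_j)\circ\Phi_j^{-1}.
\]
The first term on the left has zero first moment by (1). The first moment of the second is $-\int\Omega^a_j\nabla^\perp\Psi^a_j$, which vanishes by the oddness of $K$ and the definition of $V_j$. Hence $\int\Phi_jW\partial_\theta H_j\,dy=0$. The coefficient of $\e^n$ in this identity gives $\int y\,W\partial_\theta R_j\,dy=0$, as required.

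By Lemma~\ref{coercive}, solve $\LL g_j=-R_j$. Let $f_j$ be the smooth solution of $-\partial_\theta f_j=g_j$ with zero angular mean. Replace $h_j$ by $h_j+\e^n\chi f_j$, where $\chi\in C_c^\infty(B(4))$ is a fixed radial function equal to $1$ on $B(3)$. Since $\int\Omega_*\nabla f_j=\int Wf_jy=0$, the constant $c_j$ changes by $O(\e^{n+1})$. Note that $\nabla^\perp f_j\cdot y=g_j$. So, up to $O(\e^{n+1})$ on $B(3)$, the map $\Phi_j$ changes by $\e^n\nabla^\perp f_j$, the profile $\Omega^a_j$ changes by $\e^nWg_j$, and $(G*\Omega^a_j)\circ\Phi_j$ changes by
\[
\e^n\big(\sigma g_j+G*(Wg_j)\big)=-\e^nR_j .
\]
The other terms of $H_j$ carry a factor $\e$, apart from functions independent of $y$, and so they change by $O(\e^{n+1})$. This completes the induction. Each operation commutes with rotations and relabellings, which gives (3). The bounds are uniform because the parameter set is compact.
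\end{proof}

From now on $M=400$. The following is the key estimate.

\begin{prop}\label{longtime}
Let $\e$ be sufficiently small, and let
\[
0\leq\gamma\leq\e,\qquad \e^{399}\leq\eta\leq\e^{100},\qquad t_1\leq\e^{-1/10}.
\]
Let $(\omega_j)$ be a smooth solution of \eqref{cluster} on $[0,t_1]$, supported in $\mathcal A$, with $\omega_{j+2}(t,ix)=\omega_j(t,x)$. Assume that $|v|\leq\eta$ on $[0,t_1]\times\mathcal A$, that $|z(0)-z^*|\leq\e$, and that $\Omega_j(0)=\Omega_j^a(z(0))$. Then on $[0,t_1]$ the centres satisfy \eqref{apart}, $\supp\Omega_j\subset B(2)$, and
\begin{gather}
\Big|\frac18\sum|z_j|^2-1\Big|\leq C\e^{9/10},\qquad |\dot z_j-V_j(z)-v(z_j)|\leq C\e^{3/4}\eta,\label{centres}\\
\|\Omega_j-\Omega_j^a(z)\|_{L^2}\leq\eta\e^{-5/4},\qquad \|\Omega_j\|_{C^n}\leq\e^{-C_n}\quad(n\geq0).\label{profiles}
\end{gather}
The constants depend only on $\Theta$ and $n$.
\end{prop}

\begin{proof}
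Write $w_j=\Omega_j-\Omega^a_j(z(t))$. We work on a time interval on which, for all $j$,
\begin{align}\label{boot}
z\in\ZZ,\quad \supp(\Omega_j\circ\Phi_j)\subset B(3/2),\quad \|w_j\|_{L^2}\leq\eta\e^{-5/4},\quad \|\nabla\Omega_j\|_{L^\infty}\leq\e^{-4},
\end{align}
and improve each of these conditions. Since $v$ is harmonic, all its derivatives are $O(\eta)$ near the cores.

{\it Step 1. The centres.} Each $w_l$ has zero mass and zero first moment. Taylor's formula therefore gives
\begin{align}\label{taylor}
|U_j[z,\Omega]-V_j|+\e^{-1}\big\|\nabla\big(P_j[z,\Omega]-P_j[z,\Omega^a]\big)\big\|_{C^1(B(4))}\leq C\e^2\max_l\|w_l\|_{L^2}.
\end{align}
With \eqref{core}, this proves the second bound in \eqref{centres}. In particular $\dot z=V^0(z)+O(\e)$, so the conserved quantities of \eqref{pv} change by $O(\e^{9/10})$. This proves \eqref{apart} and the first bound in \eqref{centres}.

{\it Step 2. The flow in a core.} We drop the index $j$. By \eqref{frame}, the function $\Omega\circ\Phi$ is transported by $\e^{-2}\nabla^\perp(H^0+\phi)$, where
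\begin{align}\label{phi}
\phi=(G*w)\circ\Phi+e,\qquad \|\nabla e\|_{C^1(B(3))}\leq C\e\eta .
\end{align}
Indeed, $e$ consists of $H-H^0$, the difference of potentials in \eqref{taylor}, the term $\psi(z+\e y)$, and the terms $\e(\dot z-V)^\perp\cdot y$ and $-\e^2S[\dot z-V]$, composed with $\Phi$ where appropriate. We have $\dot z-V=O(\eta)$ by Step 1.

From \eqref{boot} and $\|w\|_{L^\infty}^2\leq C\|w\|_{L^2}\|\nabla w\|_{L^\infty}$ we obtain
\[
\|w\|_{L^\infty}\leq C\eta^{1/2}\e^{-3},\quad \|w\|_{L^4}\leq C\eta^{3/4}\e^{-3},\quad \|w\|_{C^{1/2}}\leq C\eta^{1/4}\e^{-4}.
\]
Hence, on $B(3)$,
\begin{align}\label{phibounds}
\|\nabla\phi\|_{L^2}\leq C\eta\e^{-2},\quad \|\nabla\phi\|_{L^\infty}\leq C\eta^{3/4}\e^{-3},\quad \|\nabla\phi\|_{C^1}\leq C\eta^{1/4}\e^{-4}.
\end{align}
Normalize $\phi(0)=0$. Multiply $H^0$ and $\phi$ by a radial cutoff supported in $B(3)$ and equal to $1$ on $B(2)$, keeping their names. This does not affect the transport of $\Omega\circ\Phi$. Let $X$ and $Y$ be the flows of $\e^{-2}\nabla^\perp(H^0+\phi)$ and $\e^{-2}\nabla^\perp H^0$.

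The map $Y$ rotates each circle about the origin, through an angle which is $O(\e^{-3})$ in $C^2$. Thus $|\nabla Y^{\pm1}|\leq C\e^{-3}$ and $|\nabla^2Y^{\pm1}|\leq C\e^{-6}$. The map $Z=Y^{-1}\circ X$ is the flow of $\e^{-2}\nabla^\perp(\phi\circ Y)$, so \eqref{phibounds} gives
\begin{align}\label{flow}
\|Z^{\pm1}-\mathrm{id}\|_{C^1}\leq C\eta^{1/4}\e^{-13}\leq C\e^{12},\qquad |\nabla X^{\pm1}|\leq C\e^{-3}.
\end{align}
Since $\Omega\circ\Phi=\Omega_*\circ X^{-1}$, this improves the second and fourth conditions in \eqref{boot}.

{\it Step 3. The energy estimate.} Let $g=I\circ X^{-1}-I$. Write $\nabla H^0=\sigma_ty$. Then $g(0)=0$ and
\begin{align}\label{geq}
\e^2\partial_tg+\sigma_t\partial_\theta g+\{\phi,g\}=\partial_\theta\phi .
\end{align}
Integrating along $X$, and using \eqref{flow} with $g=(I\circ Z^{-1}-I)\circ Y^{-1}$, we find
\begin{align}\label{gbounds}
\|g\|_{L^\infty}\leq C\eta^{3/4}\e^{-6},\qquad \|\nabla g\|_{L^\infty}\leq C\eta^{1/4}\e^{-16}.
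\end{align}
Moreover
\begin{align}\label{wg}
w\circ\Phi=\Theta(I+g)-\Theta(I)=-Wg+O(g^2).
\end{align}
Define on $B(1)$
\[
\LL_tg(y)=\sigma_tg(y)+\int G\big(\Phi(y)-\Phi(y')\big)W(y')g(y')\,dy' .
\]
By \eqref{phi} and \eqref{wg}, equation \eqref{geq} takes the form
\begin{align}\label{lin}
\e^2\partial_tg+\partial_\theta\LL_tg=\mathcal E,
\end{align}
where, by \eqref{phibounds}, \eqref{gbounds} and $\eta\leq\e^{100}$,
\[
\|\mathcal E\|_{L^2(B(1))}\leq C\big(\e\eta+\eta^{3/2}\e^{-12}+\eta^{5/4}\e^{-18}\big)\leq C\e\eta .
\]

The operator $\LL_t$ is symmetric on $L^2(W)$. The functions $\Phi-\mathrm{id}$ and $\sigma_t-\sigma$ are $O(\e)$ in $C^1(B(1))$, as are their $z$-derivatives, and $|\dot z|\leq C$. Consequently the kernel $G(\Phi(y)-\Phi(y'))-G(y-y')$ and its time derivative are $O(\e)$ pointwise, and
\[
\|\LL_t-\LL\|+\|\partial_t\LL_t\|\leq C\e\quad\text{on }L^2(W).
\]
Let $\mathcal N$ be the supremum of $\|g\|_W$ over our time interval, and let $b=\eta\e^{-11/10}$. As $W$ is radial, $\langle\LL_tg,\partial_\theta\LL_tg\rangle_W=0$. So \eqref{lin} gives
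\[
\frac d{dt}\langle\LL_tg,g\rangle_W\leq C\e\mathcal N^2+C\eta\e^{-1}\mathcal N,\qquad \langle\LL_tg,g\rangle_W\leq C\e^{9/10}\mathcal N^2+Cb\,\mathcal N .
\]
It remains to bound the components of $g$ outside $\mathcal H$. The angular mean of \eqref{lin} shows that the radial component has norm at most $Cb$. The identity $\int\Phi\,(w\circ\Phi)\,dy=0$, together with \eqref{gbounds} and \eqref{wg}, gives $|\int yWg|\leq C\e\mathcal N+Cb$. Lemma~\ref{coercive} now yields
\[
c\,\mathcal N^2\leq C\e^{9/10}\mathcal N^2+Cb\,\mathcal N+Cb^2 .
\]
Therefore $\mathcal N\leq Cb$, and $\|w\|_{L^2}\leq C\eta\e^{-11/10}$ by \eqref{wg}. This improves the third condition in \eqref{boot}. By continuity, \eqref{boot} holds on $[0,t_1]$.

{\it Step 4. Higher derivatives.} Let $D_n=\sup_t\|\Omega\|_{C^n}$ and $\mathbf b=\e^{-2}\nabla^\perp\Psi$. By \eqref{flow}, on the support of $\Omega$ the flow of $\mathbf b$ between any two times has gradient at most $C\e^{-6}$. Differentiate the transport equation in \eqref{core} $n\geq2$ times. Along a trajectory, $\nabla^n\Omega$ solves a linear equation whose propagator is the $n$-th tensor power of the inverse transposed flow gradient. The source is bounded by $C_n\sum_{l=2}^n|\nabla^l\mathbf b||\nabla^{n+1-l}\Omega|$. By the Schauder estimate and interpolation,
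\[
\|\nabla^l\mathbf b\|_{L^\infty(B(2))}\leq C_l\e^{-2}\big(1+\|\Omega\|_{C^{l-1,1/2}}\big)\leq C_l\e^{-2}\big(1+D_{l-1}^{1/2}D_l^{1/2}\big).
\]
Hence $D_n\leq C_n\e^{-6n-3}(1+D_{n-1})(1+D_{n-1}^{1/2}D_n^{1/2})$. Since $D_1\leq C\e^{-4}$, the last bound in \eqref{profiles} follows by induction.
\end{proof}

We end this section with the instability of the octagon, which is classical \cite{Ha}. Near a regular octagon, describe the configurations with $z_{j+2}=iz_j$ by
\[
z_0=e^{\zeta-\xi/2},\qquad z_1=e^{i\pi/4+\zeta+\xi/2},\qquad \zeta,\xi\in\C .
\]
Rotation by $\pi/4$ followed by a shift of the labels sends $(\zeta,\xi)$ to $(\zeta,-\xi)$. We have
\begin{align}\label{moments}
\frac18\sum|z_j|^2=e^{2\Re\zeta}\cosh\Re\xi,\qquad \frac18\sum z_j^4=-e^{4\zeta}\sinh2\xi .
\end{align}
Summing over each square in \eqref{pv} gives
\[
\overline{\dot z_0/z_0}=-i|z_0|^{-2}\big(\tfrac72-2\tanh2\xi\big),\qquad \overline{\dot z_1/z_1}=-i|z_1|^{-2}\big(\tfrac72+2\tanh2\xi\big).
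\]
On the level set $\sum|z_j|^2=8$, the variable $\xi$ thus solves an odd autonomous equation with linear part $\dot{\bar\xi}=-i(8\xi-7\Re\xi)$. Put
\[
\lambda=2\sqrt2,\qquad \nu=7/2,\qquad \xi^\pm=\Re\xi\pm\lambda\Im\xi .
\]
On this level set the system reads
\begin{align}\label{saddle}
\dot\xi^\pm=\pm\lambda\xi^\pm+Q^\pm(\xi),\qquad \dot\zeta=i\nu+O(|\xi|^2),\qquad Q^\pm=O(|\xi|^3).
\end{align}
Fix a small $\delta>0$ such that $|Q^\pm|\leq\frac\lambda{16}(|\xi^+|+|\xi^-|)$ whenever $|\xi^\pm|\leq2\delta$. By the unstable manifold theorem, \eqref{pv} has a unique solution $z^u(s)$ on the level set such that
\[
\xi(s)\to0,\quad \zeta(s)-i\nu s\to0\quad(s\to-\infty),
\]
and $\xi^+$ increases from $0$ to $\delta$ on $(-\infty,0]$. It is global by \eqref{apart}. For $h\in[1,2]$, let $x_h\in(0,\delta)$ be the value of $\xi^+$ at $s=-h$. Set $\mathfrak m(s)=\frac18\sum z^u_j(s)^4$.

\begin{lem}\label{laplace}
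There is $\beta\in(0,10^{-5})$ such that, with $\varrho=\beta(\lambda+4i\nu)$,
\[
\Lambda:=\int_\R e^{-\varrho s}\,\mathfrak m(s)\,ds\neq0 .
\]
\end{lem}

\begin{proof}
By \eqref{moments}, $\mathfrak m$ is not identically zero and $|\mathfrak m(s)|\leq C\min(1,e^{\lambda s/2})$. So the integral is holomorphic in $\varrho$ on the strip $0<\Re\varrho<\lambda/2$. It is not identically zero, by the injectivity of the Fourier transform. Its zeros are therefore isolated.
\end{proof}

\section{Proof of the main result}\label{proof}

\begin{proof}[Proof of Theorem~\ref{example}]
Fix $\beta$ as in Lemma~\ref{laplace}; constants may now depend on $\beta$. Define
\begin{gather*}
A_k=\beta^{-k},\qquad \e_k=\beta^{10k},\qquad \mu_k=\e_k^{60},\qquad r_k=\mu_1\cdots\mu_{k-1}=\beta^{300k(k-1)},\\
\tau_k=\frac{20}\lambda\log\frac1{\mu_k},\qquad T_k=\frac{\tau_k}{A_k},\qquad \tau_k'=A_kT_{k+1}=\beta\tau_{k+1}.
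\end{gather*}
The $k$-th octagon will have radius $r_k$, time scale $1/A_k$ and relative core size $\e_k$. It will break up near the time $T_k$, and $T_k\downarrow0$. We note that
\begin{align}\label{short}
\tau_k'\leq2\beta\tau_k,\qquad e^{\lambda\tau_k'}\leq\e_k^{-2400\beta}\leq\e_k^{-1/40}.
\end{align}
We use the levels $k\geq k_0$, where $k_0$ is large and is chosen last. The proof has five steps.

{\it Step 1. Finite cascades.} Let $N>k_0$ and $|a|\leq\mu_N^5$. For $k_0\leq k\leq N$ put
\[
\gamma_k=8\sum_{k<j\leq N}\frac{A_jr_j^2}{A_kr_k^2}\leq\e_k,\qquad \Gamma=16\pi\sum_{j=k_0}^NA_jr_j^2 .
\]
Let $z^k(0)=z^*$ for $k<N$, and let $z^N(0)$ be given by $\zeta=0$, $\xi^+=a$, $\xi^-=0$. Fix a smooth radial $\chi_0$ of mass $1$ supported in $\{2\leq|x|\leq3\}$. Consider the global smooth solution with vorticity
\begin{align}\label{datum}
\omega(0,x)=-\Gamma\chi_0(x)+\sum_{k=k_0}^NA_k\,\omega^a\big(z^k(0);x/r_k\big),
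\end{align}
where the $k$-th term is formed with the parameters $\gamma_k,\e_k$. This solution has zero total circulation and is invariant under the rotation by $\pi/2$. Transporting the terms of \eqref{datum}, write
\[
\omega(t,x)=-\Gamma\chi(t,x)+\sum_kA_k\,\omega^k(A_kt,x/r_k).
\]
In its own time $\tau=A_kt$, the function $\omega^k$ solves \eqref{cluster} with $\gamma=\gamma_k$. The field $v=v_k$ is the rescaled velocity of all the other terms, minus $2\pi\gamma_kK$. Define
\[
m_k^\pm=\frac1{16\pi}\int x^{\pm4}\omega^k\,dx,\qquad m^+_{N+1}=0 .
\]

Suppose that on some time interval each $\omega^k$ is supported in $\mathcal A$ and $\chi$ is supported in $\{1<|x|<4\}$. If $f$ is invariant under the rotation by $\pi/2$, then
\begin{align}\label{multipole}
\overline{K*f}(x)=-\frac i{2\pi}\sum_{n\geq0}x^{-4n-1}\!\int y^{4n}f\quad\text{or}\quad\frac i{2\pi}\sum_{n\geq1}x^{4n-1}\!\int y^{-4n}f,
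\end{align}
according as $|x|$ is larger or smaller than $|y|$ for all $y\in\supp f$. Hence, on $\mathcal A$,
\begin{align}\label{field}
\bar v_k=-8i\beta^{-1}\mu_k^6\,m^+_{k+1}\,x^{-5}+b_k\,x^7+O\Big(\mu_k^{10}+\sum_{k_0\leq j<k}\frac{r_k^2}{r_j^2}|m_j^-|\Big),
\end{align}
where $b_k$ depends only on time and $|b_k|\leq C\mu_k^6$. All the moments are evaluated at the same physical time. The contribution of $\Gamma\chi$ is $O(r_k^2)$ and is included in $O(\mu_k^{10})$.

In particular $|v_k|\leq C\mu_k^2\leq\e_k^{100}$. Since $A_k=\e_k^{-1/10}$, Proposition~\ref{longtime} applies for $t\leq1$ with $\eta=\e_k^{100}$. It keeps $\supp\omega^k$ in $\{c_0\leq|x|\leq2\}$. The velocity on $\supp\chi$ is $O(\Gamma)$, so this support hardly moves. By continuity, the support assumptions and the conclusions of Proposition~\ref{longtime} hold for all $t\leq1$, uniformly in $N$ and $a$. The function $\chi$ is transported by $-\Gamma K*\chi$ plus a field whose derivatives are $O(\Gamma)$ on its support. The usual H\"older estimates thus give $\|\chi\|_{C^n}\leq C_n$.

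{\it Step 2. Motion near the octagon.} We prove by induction on $k<N$ that
\begin{align}\label{quiet}
|m_k^-|\leq\mu_k^5\quad\text{for }t\leq T_{k+1}.
\end{align}
Let $k\leq N$, and assume \eqref{quiet} at all levels $j<k$. Write $\mu=\mu_k$ and $\e=\e_k$, and let $(\zeta,\xi)$ describe the centres $z^k(\tau)$ of $\omega^k$.

For $t\leq T_k$, the sum in \eqref{field} is at most $2\mu_{k-1}^7\leq C\mu^7$. So we may apply Proposition~\ref{longtime} on $[0,\tau_k]$ with $\eta=C\mu^6$. By Proposition~\ref{normal}(3), the $\xi$-component of $V-V^0$ is odd in $\xi$, hence $O(\e|\xi|)$. From \eqref{centres}, \eqref{moments} and \eqref{saddle} we obtain, as long as $|\xi^\pm|\leq2\delta$ and $\tau\leq\tau_k$,
\begin{gather}
\dot\xi^\pm=\pm\lambda\xi^\pm+Q^\pm(\xi)+O(\e^{9/10}|\xi|)+f^\pm,\qquad |f^\pm|\leq C\mu^6,\label{xi}\\
\dot\zeta=i\nu+O(|\xi|^2+\e^{9/10}).\label{zeta}
\end{gather}
Here $f^\pm$ comes from $v_k$ and from the error $O(\e^{3/4}\mu^6)$ in \eqref{centres}.

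Let $\tau^*$ be the first time at which $|\xi^+|=\delta$, or $\tau^*=\tau_k$ if this does not happen before $\tau_k$. The two middle terms in \eqref{xi} add up to at most $\frac\lambda8(|\xi^+|+|\xi^-|)$. Hence
\[
\frac d{d\tau}\big(|\xi^-|-|\xi^+|\big)\leq-\frac{3\lambda}4\big(|\xi^+|+|\xi^-|\big)+C\mu^6 ,
\]
and so $|\xi^-|\leq|\xi^+|+C\mu^6$ on $[0,\tau^*]$. It follows that there is a constant $C_1$ such that, on this interval,
\begin{align}\label{grow}
\frac\lambda2|\xi^+|\leq\frac d{d\tau}|\xi^+|\leq2\lambda|\xi^+|\quad\text{whenever }|\xi^+|\geq C_1\mu^6 .
\end{align}
Consequently
\begin{align}\label{past}
|\xi(\tau)|\leq C\big(e^{-\lambda(\tau^*-\tau)/2}+\mu^6\big),\qquad \tau\leq\tau^* .
\end{align}

If $k<N$, then $\xi(0)=0$ and $|\xi(\tau)|\leq C\mu^6e^{2\lambda\tau}$ on $[0,\tau^*]$. By \eqref{short} and \eqref{zeta}, for any fixed $L\geq0$ and large $k_0$ we have $\tau^*>\tau_k'+L$ and
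\begin{align}\label{early}
|\xi|\leq C_L\mu^6\e^{-1/20},\qquad |\zeta-i\nu\tau|\leq\e^{4/5},\qquad \tau\leq\tau_k'+L .
\end{align}
When $\xi=0$, the function $\omega^a(z)$ is invariant under the rotation by $\pi/4$, so $\int x^{-4}\omega^a=0$. This integral is smooth in $z$, uniformly in $\e$. Together with \eqref{profiles}, this gives $|m_k^-|\leq C(|\xi|+\mu^6\e^{-5/4})\leq\mu^5$ for $\tau\leq\tau_k'$. The induction is complete, and \eqref{xi}--\eqref{past} hold at every level.

Define $E_k(a)=\xi^+(\tau^*)\in[-\delta,\delta]$. This is a continuous function of $a$. Indeed, the centres depend continuously on $a$, and by \eqref{grow} the quantity $|\xi^+|$ increases whenever it is close to $\delta$.

{\it Step 3. Transfer to the next level.} We claim that for each $k_0\leq k<N$ there are $h_+,h_-\in[1,2]$ such that
\begin{align}\label{transfer}
E_{k+1}(a)=x_{h_\pm}\quad\Longrightarrow\quad E_k(a)=\pm\delta .
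\end{align}
Below, $o(1)$ refers to $k\to\infty$ with $L$ fixed, and is uniform in $k_0$, $N$, $a$ and $h$.

Suppose that $E_{k+1}(a)=x_h$ with $h\in[1,2]$. Since $x_h<\delta$, we have $\tau^*=\tau_{k+1}$ at level $k+1$. We first show that
\begin{align}\label{shadow}
e^{-i\nu(\tau_{k+1}+h)}z^{k+1}(\tau_{k+1}+s)=z^u(s-h)+o(1),
\end{align}
locally uniformly in $s\in\R$. By Step 1, the left side stays in $\ZZ$ and solves \eqref{pv} with an error $O(\e_{k+1})$. So any sequence of such functions with $k\to\infty$ has a subsequence along which $h$ converges and the functions converge to a solution of \eqref{pv} with $\sum|z_j|^2=8$. By \eqref{past}, \eqref{zeta} and $\e_{k+1}^{9/10}\tau_{k+1}\to0$, the limit satisfies
\[
|\xi^+(s)|\leq\delta,\qquad |\xi(s)|\leq Ce^{\lambda s/2},\qquad |\zeta(s)-i\nu(s-h)|\leq Ce^{\lambda s}\qquad(s\leq0),
\]
and $\xi^+(0)=x_h$. The only such solution is $z^u(s-h)$. This proves \eqref{shadow}.

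Since $m^+_{k+1}=\frac18\sum(z^{k+1}_j)^4+O(\e_{k+1})$, we deduce that
\begin{align}\label{signal}
m^+_{k+1}(\tau_{k+1}+s)=e^{4i\nu(\tau_{k+1}+h)}\mathfrak m(s-h)+o(1)
\end{align}
locally uniformly. Also, by \eqref{moments} and \eqref{past},
\begin{align}\label{tail}
|m^+_{k+1}(\tau_{k+1}+s)|\leq C(e^{\lambda s/2}+\e_k),\qquad -\tau_{k+1}\leq s\leq0 .
\end{align}

We now compute $f^+$ at level $k$ for $\tau\leq\tau_k'+L$. A field $v$ contributes $\overline{v(z_1)/z_1}-\overline{v(z_0)/z_0}$ to $\dot{\bar\xi}$, and $\xi^+=\Re((1+i\lambda)\bar\xi)$. When $\xi=0$ we have $z_1^4=-z_0^4$. So the term $b_kx^7$ in \eqref{field} contributes only $O(\mu^6|\xi|)$. Using \eqref{early} for the first term of \eqref{field}, we get
\[
f^+=\beta^{-1}\mu^6\Re\big(c_1e^{-4i\nu\tau}m^+_{k+1}(\tau/\beta)\big)+O(\mu^6\e^{1/2}),\qquad c_1=16i(1+i\lambda).
\]
Apply Duhamel's formula to \eqref{xi} on $[0,\tau_k'+L]$. By \eqref{early}, all terms other than $\lambda\xi^+$ and the main part of $f^+$ are $O(\mu^6\e^{1/2})$. By \eqref{short}, they are amplified by at most $C_L\e^{-1/40}$. With the substitution $\tau=\beta(\tau_{k+1}+s)$ we obtain
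\[
\frac{\xi^+(\tau_k'+L)}{\mu^6e^{\lambda L}}=\Re\Big(c_1e^{-4i\nu\beta\tau_{k+1}}\int_{-\tau_{k+1}}^{L/\beta}e^{-\varrho s}m^+_{k+1}(\tau_{k+1}+s)\,ds\Big)+o(1).
\]
By \eqref{tail} and \eqref{short}, the part $s\leq-S$ of the integral is at most $Ce^{-\lambda S/4}+C\e^{39/40}$. Hence \eqref{signal} gives
\begin{align}\label{response}
\frac{\xi^+(\tau_k'+L)}{\mu^6e^{\lambda L}}=e^{-\beta\lambda h}\Re\Big(c_1e^{4i\nu(1-\beta)(\tau_{k+1}+h)}\int_{-\infty}^{L/\beta-h}e^{-\varrho s}\mathfrak m(s)\,ds\Big)+o(1).
\end{align}

Fix $L$ so large that the last integral is within $|\Lambda|/8$ of $\Lambda$ for all $h\in[1,2]$, and that $e^{\lambda L}|c_1\Lambda|\geq8C_1$. Since $4\nu(1-\beta)>2\pi$, there are $h_\pm\in[1,2]$ with
\[
c_1\Lambda\,e^{4i\nu(1-\beta)(\tau_{k+1}+h_\pm)}=\pm|c_1\Lambda| .
\]
As $e^{-\beta\lambda h}\geq1/2$, formula \eqref{response} with $h=h_\pm$ gives $\pm\xi^+(\tau_k'+L)\geq C_1\mu^6$ when $k_0$ is large. The time left before $\tau_k$ is at least $\frac9{10}\tau_k$, and $e^{\frac\lambda2\cdot\frac9{10}\tau_k}=\mu^{-9}$. By \eqref{grow}, $\xi^+$ reaches $\pm\delta$ before $\tau_k$. This proves \eqref{transfer}.

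{\it Step 4. Choice of $a$.} Let $J_{N+1}=[-\mu_N^5,\mu_N^5]$. By \eqref{grow}, $E_N(\pm\mu_N^5)=\pm\delta$. Suppose that $E_k$ takes both values $\pm\delta$ on a compact interval $J_{k+1}$. By continuity there is a compact interval $J_k\subset J_{k+1}$ with $E_k(J_k)=[x_2,x_1]$. If $k>k_0$, then \eqref{transfer} shows that $E_{k-1}$ takes both values $\pm\delta$ on $J_k$. Descending to $k_0$, we find for each $h\in[1,2]$ a number $a=a(N,h)$ such that
\begin{align}\label{choice}
E_{k_0}(a)=x_h,\qquad E_k(a)\in[x_2,x_1]\quad(k_0\leq k\leq N).
\end{align}
For this $a$, the number $E_k(a)$ is the value of $\xi^+$ at level $k$ at the physical time $T_k$. Let $u_N$ be the corresponding smooth solution.

{\it Step 5. The limit $N\to\infty$.} Let $\omega_{(k)}=A_k\omega^k(A_kt,x/r_k)$. It is supported in $B(2r_k)$. Since $\log(1/\e_k)$ is linear in $k$ and $\log(1/r_k)$ is quadratic, \eqref{profiles} gives
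\[
|\nabla^n\omega_{(k)}|\leq C_{n,\alpha}r_k^{-n-\alpha}\qquad(n\geq0,\ 0<\alpha<1),
\]
uniformly in $N$ and $t\leq1$. Therefore
\[
|\nabla^nK*\omega_{(k)}|\leq C r_k^{1-n-\alpha}\ \text{ on }\R^2,\qquad |\nabla^nK*\omega_{(k)}|\leq Cr_k^{2-\alpha}|x|^{-1-n}\ \text{ for }|x|\geq4r_k .
\]
Summing over $k$, we obtain \eqref{pointwise} for $u_N$ and $n\geq1$. The case $n=0$ follows by integration, because $u_N(t,0)=0$ by symmetry. The total circulation is zero, so \eqref{multipole} gives
\begin{align}\label{far}
|\nabla^nu_N|\leq C_n|x|^{-5-n},\qquad |x|\geq5 .
\end{align}

By the transport equation, $\chi$ and each of the eight parts of each $\omega_{(k)}$ are Lipschitz in time with values in $C^n$, uniformly in $N$. Along a diagonal subsequence they all converge in $C([0,1];C^n)$ for every $n$. Then $u_N$ converges to a field $u^h$ in $C([0,1];C^n_{\rm loc}(\R^2\setminus\{0\}))$, and $u^h$ satisfies \eqref{pointwise} and \eqref{far}.

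Take a smooth partition of unity consisting of functions $\varphi(2^lx)$, $l\geq0$, with $\varphi$ supported in an annulus inside $B(5)$, and one function supported away from the origin. Let $1\leq p\leq\infty$ and $0<s<1+2/p$. By \eqref{pointwise} and \eqref{interp},
\[
\|\varphi(2^l\cdot)u_N(t)\|_{B^s_{p,1}}\leq C2^{l(s-1-2/p+\alpha)} ,
\]
which is summable in $l$ for small $\alpha$. Each piece converges in $C([0,1];B^s_{p,1})$; for the outer piece we use \eqref{far}. Hence $u_N\to u^h$ in $C([0,1];B^s_{p,1})$. In particular the convergence holds in $C([0,1];L^4)$, so $u^h$ is a solution. This proves (1) and (3).

In \eqref{datum}, only the term $k=N$ depends on $a$. The numbers $\Gamma$ and $\gamma_k$ converge as $N\to\infty$. So $u_0=u^h(0)$ does not depend on $h$. It is invariant under the rotation by $\pi/4$, by Proposition~\ref{normal}(3).

The centres $z^k$ converge uniformly in time, and \eqref{choice} passes to the limit. By \eqref{moments}, at the time $T_k$ we have $|m_k^+|\geq cx_2-C\e_k>0$. This moment would vanish if the vorticity were invariant under the rotation by $\pi/4$. This proves (2).

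Finally, the eight cores of level $k_0$ lie in small, well separated discs which move continuously from fixed initial positions. Their labelled centres are therefore determined by $u^h$. At the time $T_{k_0}$ they satisfy $\xi^+=x_h$, and $h\mapsto x_h$ is injective. So the solutions $u^h$ are pairwise distinct.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
For $s<1+2/p$, uniqueness fails by Theorem~\ref{example}. For $s\geq1+2/p$ we have $\mathcal X\subset B^{1+2/p}_{p,\infty}$, and Proposition~\ref{unique} below applies.
\end{proof}

\appendix

\section{Uniqueness in the critical and subcritical spaces}

The following statement is known in substance. We give the proof, which follows Yudovich \cite{Yu63}, so that Theorem~\ref{main} is proved in full.

\begin{prop}\label{unique}
Let $d\geq2$ and $1\leq p<\infty$. Two solutions of the Euler equations in $L^\infty(0,T;B^{1+d/p}_{p,\infty}(\R^d))$ with the same datum coincide.
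\end{prop}

\begin{proof}
Let $u,v$ be the solutions, $w=u-v$ and $r=2p$. Both solutions are bounded. For $r\leq m<\infty$, Bernstein's inequality gives $\|\Delta_j\nabla u\|_{L^m}\leq C2^{-jd/m}$, and likewise for $v$. Thus
\[
\|\nabla u\|_{L^m}+\|\nabla v\|_{L^m}\leq Cm .
\]
In particular $w$ is bounded in $W^{1,r}$ and Lipschitz in time with values in $L^r$. Since $\nabla\cdot(v\cdot\nabla w)=\nabla\cdot(w\cdot\nabla v)$, it solves
\[
\partial_tw+v\cdot\nabla w=-w\cdot\nabla u-\nabla(-\Delta)^{-1}\nabla\cdot\big(w\cdot\nabla u+w\cdot\nabla v\big).
\]
The Riesz transforms are bounded on $L^r$. For $m\geq2r$, H\"older's inequality therefore gives
\[
\frac d{dt}\|w\|_{L^r}\leq Cm\|w\|_{L^{rm/(m-r)}}\leq Cm\|w\|_{L^r}^{1-r/m},
\]
with $C$ independent of $m$. Hence $\|w(t)\|_{L^r}\leq(Crt)^{m/r}$. Letting $m\to\infty$ shows that $w=0$ for $t<1/(Cr)$. We repeat the argument until $[0,T]$ is covered.
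\end{proof}

\end{document}
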